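# Long-time dynamics for capillary drops and vortex sheets close to the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a closed interface with surface tension between two ideal irrotational fluids in $\mathbb R^3$. We prove that a Gevrey perturbation of size $\varepsilon$ of the sphere stays of size $\varepsilon$ for times $\varepsilon^{-N}$, for every $N$. The result holds for almost every density ratio and for every rational one. It therefore covers the vortex sheet between fluids of equal density, the incompressible bubble, and Rayleigh's liquid drop, which has no parameter and has exact resonances. No symmetry is assumed. At low frequencies we confine the resonances using a bound for integer points on hyperelliptic curves. At high frequencies we use an exponential weight transported by the linearized flow.

*Keywords:* capillary drop, vortex sheets, almost global existence, Birkhoff normal form, integer points on curves.

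## 1. Presentation of the problem and main result

A round interface with surface tension is an equilibrium, and its linear oscillations were computed by Rayleigh and Lamb [La]. In the plane, Murgante, Roulley and Scrobogna [MRS] proved almost global existence near the circular vortex sheet for almost every Weber number below a threshold. Their proof needs a parameter to remove resonances, and it needs the interface to be a curve. We treat the three-dimensional problem, including the cases where no parameter is available.

A surface $\Gamma(t)$ separates a bounded region $\Omega^-(t)$ of volume $4\pi/3$ from its exterior $\Omega^+(t)$. We choose units in which the surface tension is $1$ and the densities are $\rho^-=\rho$ and $\rho^+=1-\rho$, with $\rho\in[0,1]$. Write $[\![f]\!]=f^--f^+$. The velocity potentials solve

$$
\begin{cases}
\Delta\phi^\pm=0 &\text{in }\Omega^\pm(t),\qquad \phi^+\to0\text{ at infinity},\\
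V=\partial_{\mathbf n}\phi^\pm&\text{on }\Gamma(t),\\
[\![\rho^\pm(\phi^\pm_t+\frac12|\nabla\phi^\pm|^2)]\!]+\mathcal C=\text{const}(t)&\text{on }\Gamma(t).
\end{cases}\tag{1.1}
$$

Here $V$ is the normal velocity and $\mathcal C$ is the sum of the principal curvatures. A fluid of zero density is discarded. The cases $\rho=1,\frac12,0$ are the drop, the three-dimensional version of the system of [MRS], and the bubble.

Let $\Pi_n$ be the projection of $L^2(\mathbb S^2)$ onto the spherical harmonics of degree $n$. Put $f_n=\Pi_nf$ and $D=\sum n\Pi_n$. We write $\|\cdot\|_s$ for the norm of $H^s(\mathbb S^2)$ and $\|\cdot\|=\|\cdot\|_0$. We parametrize

$$
\Gamma(t)=\{c(t)+r(t,x)x:\ x\in\mathbb S^2\},\qquad r=(1+3\eta)^{1/3},\qquad \psi=[\![\rho^\pm\phi^\pm]\!]\big|_\Gamma .
$$

The volume constraint reads $\Pi_0\eta=0$, and $\psi$ is defined modulo constants. The centre $c(t)$ is fixed by the condition $\Pi_1\eta=0$. The linear frequencies are

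$$
\omega_n=\sqrt{\frac{(n-1)n(n+1)(n+2)}{n+\rho}},\qquad n\ge2. \tag{1.2}
$$

**Theorem 1.1 (Almost global existence near the sphere).** *There is a set $\mathcal B\subset[0,1]$ of measure zero, containing no rational number, with the following property. Let $\rho\in[0,1]\setminus\mathcal B$, $\theta_0\in(0,1]$, and let $N\ge1$, $s_*\ge10$ be integers. There are $\varepsilon_0,C>0$ such that, if $0<\varepsilon<\varepsilon_0$ and the initial datum $(\eta^0,\psi^0)$ satisfies*

$$
\Pi_0\eta^0=\Pi_1\eta^0=0,\qquad \sum_{n\ge1}e^{2n^{\theta_0}}\big(\|\eta^0_n\|^2+\|\psi^0_n\|^2\big)\le\varepsilon^2, \tag{1.3}
$$

*then (1.1) has a unique solution $(\eta,\psi)\in C^0([-\varepsilon^{-N},\varepsilon^{-N}];H^{s_*+1/4}\times \dot H^{s_*-1/4})$, and*

$$
\sup_{|t|\le\varepsilon^{-N}}\Big(\|\eta(t)\|_{s_*+\frac14}+\|\psi(t)\|_{s_*-\frac14}+|\dot c(t)|\Big)\le C\varepsilon .
$$

**Remark 1.2.**

1. For the drop there are exact resonances, such as $\omega_4=3\omega_2$, $\omega_8=2\omega_5$ and $\omega_{16}=2\omega_{10}$; see [NB]. Shao [Sh1] raised the question of the lifespan of nearly spherical drops and related it to integer points on elliptic curves. He conjectured that there are finitely many three-wave resonances. We do not need this conjecture.

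2. Local well-posedness is proved in [BG, SZ, Sh2]. To our knowledge, no long-time result comparable to Theorem 1.1 was known near the sphere. For three-dimensional gravity-capillary waves over $\mathbb T^2$, the lifespans $\varepsilon^{-5/3+}$ [IP] and $\varepsilon^{-2}$ [FMM] are known for almost all parameters. Almost global existence is known for one-dimensional interfaces [BD, BMM, MRS] and for Klein–Gordon equations on spheres [BDGS, De], again for almost all parameters.

3. Those results concern Sobolev data, whereas our method needs (1.3). After lowering $\theta_0$, condition (1.3) covers every analytic or Gevrey class. We do not prove the theorem for Sobolev data, and global existence remains open.

**Ideas of the proof.** We split the frequencies into three ranges.

- *Low frequencies.* A resonance splits into relations among modes whose squared frequencies agree modulo rational squares. By a theorem of Evertse and Silverman [ES], each such class is small. Simultaneous Diophantine approximation, in the spirit of [Lo, GHL], then gives a nonnegative conserved quantity of the normal form that ignores the first modes and controls all distant ones.
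- *Intermediate frequencies*, up to a large power of $1/\varepsilon$. Averaging along the periodic group $e^{itD}$, as in [We, BGMR], gives an almost invariant of the linearized flow. It is only polynomially accurate. Used as an exponential weight, it nevertheless gives exponentially small transfer of energy, as in adiabatic theory [Ne].
- *The remaining frequencies.* These may grow like $e^{Ct}$, but they start from a size much smaller than $\exp(-\varepsilon^{-N})$.

**Structure of the manuscript.** Section 2 contains the Hamiltonian formulation and the arithmetic, and Section 3 the parameters and operator classes. We linearize at high frequency in Section 4 and prove the weighted linear estimate in Section 5. Section 6 concludes the proof.

## 2. Hamiltonian structure and resonances

### 2.1 Derivation of the Hamiltonian formulation

Let $Y_1,Y_2,Y_3$ be the rotation fields, so that $\nabla f\cdot\nabla g=\sum Y_jf\,Y_jg$ on $\mathbb S^2$. Following [Za, BB], set $\mathcal H=\mathcal K+|\Gamma|-4\pi$, where

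$$
\mathcal K(\eta,\psi)=\min\Big\{\sum_\pm\frac{\rho^\pm}2\int_{\Omega^\pm}|\nabla\phi^\pm|^2:\ [\![\rho^\pm\phi^\pm]\!]=\psi+\text{const on }\Gamma\Big\}.
$$

The minimizer is harmonic, with a common normal derivative of zero mean. Hadamard's formula gives

$$
\delta_\psi\mathcal H=\partial_{\mathbf n}\phi\,\frac{dS}{d\sigma},\qquad
\delta_\eta\mathcal H=[\![\tfrac12\rho^\pm|\nabla\phi^\pm|^2]\!]-r^{-2}[\![\rho^\pm\partial_r\phi^\pm]\!]\,\delta_\psi\mathcal H+\mathcal C .
$$

Translations are generated by the impulse $P=\int_\Gamma\psi\,\mathbf n\,dS$, whose components Poisson commute with each other and with $\mathcal H$. Hence (1.1) is equivalent to

$$
\eta_t=\delta_\psi(\mathcal H-\dot c\cdot P),\qquad \psi_t=-\delta_\eta(\mathcal H-\dot c\cdot P)\quad\text{modulo constants},\tag{2.1}
$$

and $P$ is conserved. Since $\mathbf n\,dS=(r^2x-r\nabla r)\,d\sigma$,

$$
p:=\frac3{4\pi}P\cdot x=\Pi_1\Big(r^2\psi+\sum_jY_j(\psi\, rY_jr)\Big).\tag{2.2}
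$$

For small $\eta$, this determines $\psi_1$ in terms of $\eta$, $\Pi_{\ge2}\psi$ and $p$. Let $\alpha_n=(n-1)(n+2)$ and $\beta_n=n(n+1)/(n+\rho)$. Define $u=(u^1,u^2)$ by

$$
u_1=(0,p),\qquad u_n=\big((\alpha_n/\beta_n)^{1/4}\eta_n,\ (\beta_n/\alpha_n)^{1/4}\psi_n\big)\quad(n\ge2).
$$

Let $H(u)$ be $\mathcal H$ in these variables. Its quadratic part is $\frac12\langle\omega u,u\rangle$, where $\omega=\sum\omega_n\Pi_n$ and, by convention, $\omega_1=\beta_1$.

**Proposition 2.1.** *For small solutions, (1.1) is equivalent to*

$$
\partial_tu=J\,\Pi_{\ge2}\nabla H(u),\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\tag{2.3}
$$

*Proof.* The condition $\Pi_1\eta_t=0$ says that $\partial_{\psi_1}(\mathcal H-\dot c\cdot P)=0$, which determines $\dot c$. By the chain rule, the derivatives of $\mathcal H$ at fixed $P$ are then those of $\mathcal H-\dot c\cdot P$ at fixed $\psi_1$. This gives (2.3).

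Conversely, given a solution of (2.3), define $\dot c$ and $\psi_1$ in this way. Then (2.1) holds up to a defect of degree one in the equation for $\psi$. Since $P$ is constant and commutes with $\mathcal H-\dot c\cdot P$, this defect lies in the kernel of $\partial_{\psi_1}P$. That kernel is trivial. ∎

### 2.2 Taylor expansion of the Hamiltonian

**Proposition 2.2.** *Near zero, $H=\sum_{m\ge2}H_m(u,\dots,u)$, where the $H_m$ are symmetric, rotation invariant forms and*

$$
|H_m(v_1,\dots,v_m)|\le C^m\|v_1\|_{3/4}\|v_2\|_{3/4}\prod_{j\ge3}\|v_j\|_4 .\tag{2.4}
$$

*If $v_1$ has only a first component and $v_2$ only a second one, then $\|v_1\|_{3/4}$ can be replaced by $\|v_1\|_{1/4}$.*

*Proof.* Call a power series in $(\eta,\psi)$ *regular* if its $m$-linear terms are bounded by $C^m$ times the product of the norms of the arguments, where any one or two arguments are measured in $H^{1/2}$ and the others in $H^3$. Products and analytic functions of regular series are regular. We show that $\mathcal K$ and $P$ are regular by flattening the domain, as in [NR].

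Let $\tilde\eta$ be the harmonic extension of $\eta$ to each side of $\mathbb S^2$, times a radial cutoff equal to $1$ near $\mathbb S^2$. Change variables by $\Psi(X)=(1+3\tilde\eta(X))^{1/3}X$. Then

$$
\mathcal K=\min_{v\in\mathcal G}\tfrac12\langle \mathsf P(f+v),f+v\rangle,
$$

with the following notation:

- the scalar product is that of $L^2(\rho^\pm dX)$;
- $f$ is the minimizing gradient for $\eta=0$;
- $\mathcal G$ is the space of gradients with $[\![\rho^\pm\phi^\pm]\!]$ constant on $\mathbb S^2$;
- $\mathsf P-I$ is a convergent power series in $(\tilde\eta,\nabla\tilde\eta)$, with smooth coefficients and no constant term.

The fields $f,\tilde\eta,\nabla\tilde\eta$ are bounded in $L^2$ by the $H^{1/2}$ norms of $\psi,\eta$. They are bounded in the algebra $\mathcal Y=H^2(\mathbb R^3\setminus\mathbb S^2)\subset L^\infty$ by the $H^3$ norms. The orthogonal projection $Q$ onto $\mathcal G$ is bounded on $\mathcal Y$, by elliptic regularity for the transmission problem on the sphere. Solving $Q\mathsf P(f+v)=0$ gives

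$$
2\mathcal K=\langle \mathsf Pf,f\rangle-\sum_{j\ge0}(-1)^j\langle \mathsf Pf,(Q(\mathsf P-I))^jQ\mathsf Pf\rangle .
$$

Mark two arguments in a multilinear term. The parts of the chain to the right and to the left of the marked factors produce fields in $\mathcal Y$; on the left we use $Q^*=Q$. The part between them is bounded on $L^2$. Hence $\mathcal K$ is regular.

So is $P=\int_{|X|<1}\operatorname{cof}(\nabla\Psi)\nabla\tilde\psi\,dX$, where $\tilde\psi$ is the harmonic extension of $\psi$. It follows that $\psi_1$, and then the reduced kinetic energy, are regular.

The area is the integral of an analytic function of $(\eta,\nabla\eta)$. It obeys the same bounds with $H^1$ in place of $H^{1/2}$. We conclude because $\eta\sim D^{-1/4}u^1$ and $\psi\sim D^{1/4}u^2$. ∎

Write $\nabla H=\omega u+\sum_{m\ge3}X_m(u,\dots,u)$, and let $A_m(v)$ be the Hessian of $H_m$ at $v$. By (2.4), if $v_j$ has degree $n_j$, then

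$$
\|\Pi_nX_m(v_1,\dots,v_{m-1})\|\le C^m(nn_1)^{3/4}\|v_1\|\prod_{j\ge2}n_j^4\|v_j\|.\tag{2.5}
$$

By rotation invariance, the left side vanishes unless $|n-n_1|\le\sum_{j\ge2}n_j$. We call this the *triangle rule*.

A *multiplier* will mean an operator $f(D)$ from a fixed finite list, where for large $n$ we have $f(n)=n^\mu F(1/n)$ with $\mu\in\frac14\mathbb Z$ and $F$ analytic at $0$. The list includes $\Pi_0$ and $\Pi_1$.

**Proposition 2.3.**

(i) *Each entry of $A_m(v)$ is a linear combination of words of at most $Cm$ letters, with coefficients of total modulus at most $C^m$. The letters are multipliers, fields $Y_j$, and multiplications by functions. If $v=\Pi_{\le K}v$ and $\|v\|\le1$, these functions are spherical polynomials. Their degrees add up to at most $mK$, and the product of their sup norms is at most $(CmK)^{Cm}$.*

(ii) *For fixed $m$, $A_m(v)$ is a pseudodifferential operator of order $3/2$, whose off-diagonal entries have order $1$. Its polarization depends continuously on its arguments in $C^\infty$.*

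*Proof.* Consider expressions built from the arguments by products, fields $Y_j$ and multipliers. Call a formal series *admissible* if its part of degree $m$ is a combination of such expressions, each with at most $Cm$ operations, with coefficients of total modulus at most $C^m$. By the method of majorants, admissibility is preserved by products and substitutions. It is also preserved by solving $w=F(u,w)$ when $F$ has no constant term and no term linear in $w$ alone.

We follow [CS]. Put $D^-=D$ and $D^+=-D-1$. For a spherical polynomial $f$ of zero mean, the harmonic function $|X|^{D^\pm}f$ has the following trace and flux density on $\Gamma$:

$$
T^\pm f=\sum_{j\ge0}\frac{(\log r)^j}{j!}(D^\pm)^jf,\qquad F^\pm f=r\,T^\pm D^\pm f-\sum_jY_jr\;T^\pm Y_jf .
$$

The Neumann-to-Dirichlet maps therefore have the Taylor series $\mathcal N^\pm=\Pi_{\ge1}T^\pm(F^\pm)^{-1}$. Moreover $2\mathcal K=\langle\psi,(\rho^-\mathcal N^--\rho^+\mathcal N^+)^{-1}\psi\rangle$. Together with (2.2), this shows that $H$ is admissible.

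An expression is a tree. Mark two leaves and integrate by parts along the path joining them. This gives a word whose multiplication letters are the branches leaving the path, evaluated at $v$. Each operation on a polynomial of degree at most $mK$ costs at most $(CmK)^C$ in sup norm. This proves (i).

A word is a polyhomogeneous operator depending continuously on the functions in it. By Proposition 2.2, the homogeneous terms of order above $3/2$ cancel in the sum, as do those of order above $1$ off the diagonal. This proves (ii). ∎

### 2.3 Arithmetic of the frequencies

**Proposition 2.4.** *There is a null set $\mathcal B$, containing no rational number, such that the following holds for $\rho\notin\mathcal B$ and every $m$. Consider sums $S=\sum\sigma_i\omega_{n_i}$ of at most $m$ terms, with $\sigma_i=\pm1$ and $n_i\ge2$.*

(i) *If $S\neq0$, then $|S|\ge C^{-1}(\max n_i)^{-C}$.*

(ii) *For every large $X$ there are numbers $0\le\mu_n\le\omega_n$ such that*

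$$
\mu_n=0\ \ (n\le X),\qquad \mu_n\ge1\ \ \big(n\ge \exp X^{\theta_0/4}\big),\qquad S=0\ \Rightarrow\ \sum\sigma_i\mu_{n_i}=0 .
$$

*Proof.* **Step 1: rational $\rho$.** The number $S$ is algebraic of degree at most $2^m$. Its denominator and its conjugates are polynomially bounded in $\max n_i$. Taking the norm gives (i).

There is a fixed $f\in\mathbb Z[X]$ with distinct rational roots such that $\omega_n^2$ equals $f(n)$ modulo rational squares. Its degree is $3$ if $\rho\in\{0,1\}$ and $5$ otherwise. For squarefree $d$, let

$$
\mathcal C_d=\{n\ge2:\omega_n\in\mathbb Q\sqrt d\}.
$$

Square roots of distinct squarefree integers are linearly independent. So $S=0$ forces the partial sum over each class $\mathcal C_d$ to vanish, and we may define $\mu$ class by class. If a class does not meet $[2,X]$, take $\mu_n=\omega_n$ on it.

We use the following case of [ES, Theorem 1(b)]. *If $g\in\mathbb Z[X]$ has distinct roots, at least three of them rational, and its discriminant has $q$ prime factors, then $g(n)$ is a nonzero square for at most $C^{q+1}$ integers $n$, with $C$ absolute.*

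If $\mathcal C_d$ meets $[2,X]$, then $d\le CX^5$. Applying the theorem to $g=df$ shows that $B:=\#\mathcal C_d\le X^{o(1)}$. Put

$$
\tau^{-1}=2(2m)^{B+1}\max_{2\le n\le X}\omega_n .
$$

By Dirichlet's theorem, there is an integer $1\le q\le(2m)^B$ such that $q\tau\omega_n$ is within $1/(2m)$ of an integer $\mu_n$ for all $n\in\mathcal C_d$.

Clearly $0\le\mu_n\le\omega_n$, and $\mu_n=0$ for $n\le X$. Also $\mu_n\ge1$ as soon as $\omega_n\ge\tau^{-1}$, and $\tau^{-1}\le\exp(X^{o(1)})$. If $\sum\sigma_i\omega_{n_i}=0$ within the class, the integer $\sum\sigma_i\mu_{n_i}$ has modulus at most $1/2$, so it is zero.

**Step 2: almost every $\rho$.** Write $S=\sum c_n\omega_n$ with distinct $n$, and suppose that some $c_n\ne0$. Multiply the sums $\sum\pm c_n\omega_n$ over all choices of signs, and clear denominators. This gives an integer polynomial in $\rho$ of bounded degree and polynomially bounded height. It is nonzero, because each factor is unbounded near $\rho=-n$.

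For almost every $\rho$, nonzero integer polynomials of bounded degree are bounded below at $\rho$ by a constant times a negative power of their height [Ma]. This gives (i). It also shows that $S=0$ only if all $c_n$ vanish, so (ii) holds with $\mu_n=\mathbf 1_{n>X}$. ∎

## 3. Functional setting

### 3.1 Parameters and weight

We fix, in this order,

$$
\theta=\min(\tfrac{\theta_0}2,10^{-3}),\quad M_0=\lceil200e^{(N+1)/\theta}\rceil,\quad M=1000(M_0+N+s_*),\quad m_*=2M+N+10 .
$$

Next we fix $a\in(0,\frac12)$, small in terms of $m_*$ and $\rho$ (see Lemma 6.1), and

$$
j_*=\lceil(4M_0+2N+4)/a\rceil,\qquad k=j_*+s_*+8,\qquad s=\tfrac32k-\tfrac34 .
$$

Note that $2as\le M-2$. Constants may depend on these numbers, but not on $\varepsilon$, on time, or on the frequency cutoffs. Finally, $\varepsilon$ is small, and

$$
\ell=\log\tfrac1\varepsilon,\quad T=\varepsilon^{-N},\quad\lambda_0=e^{2\sqrt\ell},\quad\lambda_1=\varepsilon^{-a},\quad\Lambda=\varepsilon^{-M_0}.
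$$

Let $\chi_0$ be smooth and nondecreasing, with $\chi_0=0$ on $(-\infty,1]$ and $\chi_0=1$ on $[2,\infty)$. Define

$$
\Phi(y)=M\ell\,\exp\Big(\theta\int_1^y\chi_0\big(\tfrac z{\lambda_1}\big)\Big(1-\chi_0\big(\tfrac{2z}\Lambda\big)\Big)\frac{\ell}{\ell+\log z}\,\frac{dz}z\Big),\qquad\bar\Phi=\Phi\,\mathbf 1_{(\lambda_0,\infty)} .
$$

Then $\Phi=M\ell$ on $[1,\lambda_1]$, and $\Phi$ is constant on $[\Lambda,\infty)$. The function $y^{-\theta}\Phi$ is nonincreasing, and $|(y\partial_y)^j\Phi|\le C_j\Phi$. Estimating the integral gives

$$
\Phi(\lambda_1^2)\ge\lambda_1^{\theta/3},\qquad\Phi(\Lambda^{1/100})\ge\varepsilon^{-N-1},\qquad\Phi(y)=o(y^{\theta_0})\quad(y\ge\lambda_0),\tag{3.1}
$$

$$
\Phi(\lambda)\le\lambda^{1/500},\qquad\Phi(\lambda)\le\min(\lambda,\varepsilon^{-1})^{1/200}\,\Phi(\lambda^{1/100})\qquad(\lambda_1\le\lambda\le\Lambda).\tag{3.2}
$$

**Lemma 3.1.** *If $n_1=\max_{j<m} n_j$ and $\lambda_1/8\le n\le\sum_{j<m}n_j$, then*

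$$
\Phi(n)\le\bar\Phi(n_1)+\tfrac14\sum_{j\ge2}\bar\Phi(n_j)+2m .
$$

*Proof.* Since $\Phi'=0$ below $\lambda_1$, we have $\Phi(n)-\Phi(n_1)\le\sum_{j\ge2}\theta n_j\Phi(y)/y$ with $y=\max(n_1,\lambda_1)$. Each term is at most $\theta\Phi(n_j)$, and at most $1$ when $n_j\le\lambda_0$. If $n_1\le\lambda_0$, then $m\ge\lambda_1/(8\lambda_0)\ge M\ell=\Phi(n_1)$. ∎

### 3.2 Semiclassical operators

For $\lambda\in[\lambda_1,\Lambda]$, put

$$
h=\lambda^{-1},\qquad K=\lambda^{1/100},\qquad\nu=h^{1/2},\qquad\kappa=\max(\varepsilon,h)^{1/2}.
$$

We use the semiclassical class $\Psi_h^{-\infty}(\mathbb S^2)$. Its seminorms are given in terms of the kernel $\mathsf k(x,x')$ by

$$
\sup\ h^2(1+|x-x'|/h)^q\,\big|(Y+Y')^{\alpha}(hY)^\beta(hY')^{\beta'}\mathsf k\big| .
$$

The following facts are standard; see [Zw, Chapters 11 and 14] and [DZ, Appendix E]. In each of them, every seminorm of the result is bounded, uniformly in $h$, in terms of finitely many seminorms of the data.

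- **(S1)** The class is an algebra of $L^2$-bounded operators. For scalar $A,A'$ in the class, $h^{-1}[A,A']$ is in the class.
- **(S2)** If $F\in C_c^\infty(0,\infty)$ and $\mathcal P$ is pseudodifferential of order $\mu$, then $F(hD)$ and $h^\mu F(hD)\mathcal PF(hD)$ are in the class.
- **(S3)** (Egorov.) If $A=F(hD)AF(hD)$ is in the class, so is $e^{itD}Ae^{-itD}$ for $|t|\le\pi$.

An operator has *type at most $B$* if, under conjugation by rotations, it has only components of degree at most $B$. Types add under composition. Such an operator is the sum of its *shifts*

$$
A_q=\sum_n\Pi_{n+q}A\Pi_n=\frac1{2\pi}\int_{-\pi}^\pi e^{-iqt}e^{itD}Ae^{-itD}dt,\qquad|q|\le B .
$$

We write $A=\mathcal O(\alpha)$ if three conditions hold: $A$ has type at most $C\lambda_0$; it involves only degrees in $[\lambda/32,32\lambda]$; and each seminorm of $A$ is at most $C\lambda_0^C\alpha$. Recall that $\lambda_0=\varepsilon^{-o(1)}$. By (S3), $A=\mathcal O(\alpha)$ implies $A_q=\mathcal O(\alpha)$.

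### 3.3 Operators of finite band

Let $\mathfrak B(B)$ be the space of bounded operators of type at most $B$ whose kernel is supported in $|x-x'|\le hB$. Then $\mathfrak B(B)\mathfrak B(B')\subset\mathfrak B(B+B')$.

For $A\in\mathfrak B(B)$, the functions $t\mapsto e^{itx_j}Ae^{-itx_j}$ and $t\mapsto e^{tY_j}Ae^{-tY_j}$ have Fourier spectrum in $[-hB,hB]$ and $[-B,B]$ respectively. Bernstein's inequality gives

$$
\|[x_j,A]\|\le hB\|A\|,\qquad\|[Y_j,A]\|\le B\|A\|.\tag{3.3}
$$

For $g=\mathcal O(\alpha)$, let $g^\flat$ have kernel $\mathsf k(x,x')\,(1-\chi_0)(2|x-x'|/(h\lambda^{1/10}))$. The cutoff is rotation invariant, so it preserves the type, and $g^\flat\in\mathfrak B(\lambda^{1/10})$. By Schur's test, $\|g-g^\flat\|=O(\varepsilon^\infty\alpha)$.

**Lemma 3.2.** *If $g=\mathcal O(1)$ is scalar and $A\in\mathfrak B(B)$, then $\|[g^\flat,A]\|\le C\lambda_0^C\,hB\|A\|$.*

*Proof.* Where $|x_j|\ge\frac12$, the rotations about the other two axes give coordinates near $x$. With a partition of unity and indices taken modulo $3$,

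$$
g^\flat=\sum_{j=1}^3\iint f_j(x,t,t')\,e^{htY_{j+1}}e^{ht'Y_{j+2}}\,dt\,dt' .
$$

Differentiating $\mathsf k(x,\mathcal Rx)$ in $x$, for such a rotation $\mathcal R$, gives a derivative $Y+Y'$ plus $O(h|t|+h|t'|)$ times a derivative in $x'$. Hence

$$
\|f_j(\cdot,t,t')\|_{C^3}\le C\lambda_0^C(1+|t|+|t'|)^{-4}.
$$

By (3.3), $\|[e^{htY_j},A]\|\le h|t|B\|A\|$. Extend a function $f$ on $\mathbb S^2$ to $\mathbb R^3$ and write it as a Fourier integral. Then (3.3) also gives $\|[f,A]\|\le C\|f\|_{C^3}hB\|A\|$. The lemma follows by integrating in $t,t'$. ∎

## 4. Linearization at high frequencies

### 4.1 The Galerkin system

For $R\ge10\Lambda$, let $u=\Pi_{\le R}u$ solve

$$
\partial_tu=\mathcal J\nabla H(u),\qquad\mathcal J=J\Pi_{[2,R]},\qquad u(0)=\Pi_{\le R}u^0 .\tag{4.1}
$$

Conservation of $H$ and (2.4) give $\|u\|_{3/4}\le C\varepsilon$ as long as $\|u\|_4$ is small. Until the end of Section 6 we work on an interval $[0,T_*]$, with $T_*\le T$, on which

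$$
\|u\|_s\le\varepsilon^{1/2},\qquad\|e^{\Phi(D)}\Pi_{>\lambda_0}u\|_{3/4}\le1 .\tag{4.2}
$$

By (1.3) and (3.1), both inequalities are strict at $t=0$. Taking their geometric mean gives

$$
\sum_nn^6e^{\bar\Phi(n)/2}\|u_n\|\le C\varepsilon^{1/4}.\tag{4.3}
$$

**Lemma 4.1.** *We have $\|\partial_t^ju\|_{s-3j/2}\le C\varepsilon^{1/2}$ for $j<k$, and $\|u(t)\|_{s+3/2}\le Ce^{Ct}$.*

*Proof.* We use energies of time derivatives, as in [DH]. Let $d_i\ge0$, $d=\sum d_i$ and $S-d\ge\frac34$. Then

$$
\|X_m(v_1,\dots,v_{m-1})\|_{S-d-3/2}\le C_S^m\sum_i\|v_i\|_{S-d_i}\prod_{l\ne i}\|v_l\|_{6-d_l}.\tag{4.4}
$$

Indeed, let $n_i$ be the largest degree of an argument. Then $n\le mn_i$, so

$$
n^{S-d-3/4}n_i^{3/4}\le m^Sn_i^{S-d_i}\prod_{l\ne i}n_l^{-d_l}.
$$

Insert this in (2.5), and sum over $n_i$ by Schur's test and the triangle rule.

Put $v_j=\partial_t^ju$. Differentiating (4.1) and using (4.4) gives, by induction on $j$,

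$$
\|v_j-(\mathcal J\omega)^ju\|_{S-3j/2}\le C\varepsilon^{1/2}\|u\|_S\qquad\big(S\in\{s,s+\tfrac32\},\ S-\tfrac32j\ge\tfrac34\big).
$$

This proves the first claim. It also shows that $1+\|v_k\|_{3/4}\simeq1+\|u\|_{s+3/2}$.

Now $\partial_tv_k=\mathcal J(Av_k+F)$, where $A=d^2H(u)$ is coercive on $H^{3/4}$ by (2.4). The term $F$ is a sum of terms $X_m(v_{j_1},\dots,v_{j_{m-1}})$ with $\sum j_i=k$ and all $j_i<k$. Since $\mathcal J$ is skew, the energy $E=\frac12\langle Av_k,v_k\rangle+\langle F,v_k\rangle$ satisfies

$$
\dot E=\tfrac12\langle\dot Av_k,v_k\rangle+\langle\dot F,v_k\rangle .
$$

In $F$ and $\dot F$, every index except the largest is at most $(k+1)/2$. The corresponding factors are $O(\varepsilon^{1/2})$ in $H^4$. By (2.4), $|\langle F,v_k\rangle|\le C\|v_k\|_{3/4}$ and $|\dot E|\le C(1+\|v_k\|_{3/4}^2)$. Gronwall's lemma concludes the proof. ∎

### 4.2 The linearized operator

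Fix two functions of Gevrey class $2$:

- a cutoff $\zeta$, equal to $1$ on $[\frac18,8]$ and supported in $[\frac1{16},16]$;
- a function $\Omega>0$, equal to $y^{3/2}$ on $[\frac1{16},16]$ and to $1$ outside $[\frac1{32},32]$.

Define the self-adjoint operator

$$
\mathsf M(t)=\Omega(hD)+h^{3/2}\zeta(hD)\Big(\omega-D^{3/2}+\sum_{3\le m\le K}A_m(\Pi_{\le K}u)\Big)\zeta(hD),\qquad\mathcal L=\lambda^{3/2}J\mathsf M .
$$

**Proposition 4.2.**

(i) *There is $\mathsf M^\flat(t)\in\mathfrak B(\lambda^{1/10})$ with $\|\mathsf M-\mathsf M^\flat\|\le e^{-K}$.*

(ii) *There is $b(t)$ with $\|\mathsf M-\Omega(hD)-b\|\le C\varepsilon^{M/2}$ and $\partial_t^jb=\mathcal O(\kappa)$ for $j\le j_*+1$. The off-diagonal entries of these derivatives are $\mathcal O(\nu)$.*

*Proof.* (i) Expand $A_m$ in words by Proposition 2.3. Each word changes the degree by at most $K^2$, and it stands between two factors $\zeta(hD)$. So we may insert, next to each multiplier and each $Y_j$, a Gevrey cutoff $\zeta_2(hD)$ with $\zeta_2=1$ on $[\frac1{20},20]$ and compact support in $(0,\infty)$.

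Apart from a constant term in $\Omega$, every function of $D$ now has the form $F(h(D+\frac12))$. Here $F$ is even, has fixed compact support, and has Gevrey-$2$ norm at most $\lambda^C$. Replace $F$ by the function $F^\flat$ obtained by smoothly truncating $\hat F$ to $[-K^3,K^3]$. Then

$$
\sup_y(1+|y|)\,|F-F^\flat|(y)\le\lambda^Ce^{-K^{3/2}/C}.
$$

Since $(D+\frac12)^2=-\Delta+\frac14$, finite propagation speed for $\cos t(D+\frac12)$ gives $F^\flat(h(D+\frac12))\in\mathfrak B(K^3)$. The modified words therefore lie in $\mathfrak B(CK^4)\subset\mathfrak B(\lambda^{1/10})$. The total error is at most $\lambda^{CK}e^{-K^{3/2}/C}\le e^{-K}$.

(ii) Define $b$ as $\mathsf M-\Omega(hD)$ with $\Pi_{\le K}u$ replaced by $\Pi_{\le\lambda_0}u$ and with the sum restricted to $m\le M+3$. The error is bounded using (2.4) and (4.3). By Lemma 4.1, each $C^q$ norm of $\partial_t^j\Pi_{\le\lambda_0}u$ is at most $C\lambda_0^C\varepsilon^{1/2}$. Now apply Proposition 2.3(ii), (S2), and $\omega_n=n^{3/2}(1+O(1/n))$. ∎

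## 5. Block diagonalization and the weighted linear estimate

**Proposition 5.1.** *Let $w$ range over a bounded set of smooth real functions supported in $[\frac12,2]$. Let $1\le G\le\lambda^{1/500}$ and $W=e^{Gw(hD)}$. If $\partial_tv=\mathcal Lv+F$, then*

$$
\sup_{[0,T_*]}\|Wv\|\le Ce^{2\kappa^{1/2}G}\Big(\|Wv(0)\|+\int_0^{T_*}\|WF\|\,dt\Big).
$$

*Proof.* Write $\mathcal Df=\partial_tf-[\mathcal L,f]$ and $\Omega=\Omega(hD)$. We first build two operators that $\mathcal D$ almost annihilates. We use Lemma A.1, with formal parameter $\delta$, and work modulo $\delta^{j_*+1}$.

**Step 1: block diagonalization.** Let $\pi_\pm=\frac12(I\mp iJ)$, and consider

$$
\mathsf h=-J\Omega+\delta\,(h^{3/2}\partial_t-Jb),\qquad\mathsf Zf=\pi_+f\pi_++\pi_-f\pi_- .
$$

On $\pi_\pm f_q\pi_\mp$, the commutator with $-J\Omega$ is left multiplication by $\mp i(\Omega(hD)+\Omega(hD-hq))$. Let $\mathsf R$ divide by this factor, and set $\mathsf R\mathsf Z=0$. Both $\mathsf R$ and $\mathsf Z$ preserve the classes $\mathcal O(\alpha)$. Lemma A.1 gives $\chi=\sum\delta^j\chi_j$ such that

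$$
e^{\operatorname{ad}\chi}\mathsf h=\delta h^{3/2}\partial_t-i(\Omega+d^+)\pi_++i(\Omega+d^-)\pi_-,\qquad d^\pm=\sum_{j\ge1}\delta^jd_j^\pm ,
$$

with scalar $d_j^\pm$. Each coefficient of $\delta^j$ is a sum of expressions in which the number of factors $b$ plus the number of derivatives $h^{3/2}\partial_t$ equals $j$. Hence $\chi_j$ and $d_j^\pm$ are $\mathcal O(\kappa^j)$.

We claim that $d_j^+-d_j^-=\mathcal O(\nu)$. Expressions containing a time derivative or an off-diagonal entry of $b$ are $\mathcal O(\nu)$. So we may drop $\partial_t$ and assume that $b$ is diagonal. Let $\vartheta$ be conjugation by $\operatorname{diag}(1,-1)$. Then

$$
\vartheta\mathsf h=-\mathsf h,\qquad\vartheta\mathsf Z=\mathsf Z\vartheta,\qquad\vartheta\mathsf R=-\mathsf R\vartheta .
$$

By induction, $\vartheta\chi_j=\chi_j$, and the normal form is odd under $\vartheta$. Since $\vartheta$ exchanges $\pi_+$ and $\pi_-$, this gives $d_j^+=d_j^-$. The same bounds hold for the time derivatives needed below.

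**Step 2: averaging.** For scalar operators, let $\{f,f'\}=ih^{-1}[f,f']$. By (S1), this bracket does not lose a power of $h$. We have

$$
\{\Omega,f_q\}=i\,e_q(hD)f_q,\qquad e_q(y)=h^{-1}\big(\Omega(y)-\Omega(y-hq)\big).
$$

Take $\zeta_1$ equal to $1$ on $[\frac13,3]$ and supported in $[\frac14,4]$. On its support, $e_q/q$ is smooth and bounded below for $0<|q|\le C\lambda_0$. Define

$$
\mathsf Rf=\sum_{q\ne0}\frac{\zeta_1}{ie_q}(hD)f_q,\qquad\mathsf Zf=f_0+\sum_{q\neq0}(1-\zeta_1)(hD)f_q .
$$

The operator $w(hD)$ commutes with $\Omega$, with $\partial_t$, and with every $\mathsf Zf$ that occurs. Lemma A.1 gives series $g^\pm=w(hD)+\sum\delta^jg_j^\pm$ with

$$
\mp\delta\nu\,\partial_tg^\pm+\{\Omega+d^\pm,g^\pm\}=0,\qquad g_j^\pm=\mathcal O(\kappa^j).
$$

The two series are the same expression in $d^\pm$ and $\mp\nu\partial_t$, so $g_j^+-g_j^-=\mathcal O(\nu)$.

It follows that $e^{-\operatorname{ad}\chi}J$ and $e^{-\operatorname{ad}\chi}(g^+\pi_++g^-\pi_-)$ commute with $\mathsf h$. Truncate them at order $j_*$, set $\delta=1$, and call the results $\Sigma$ and $g$. Their commutators with $\mathsf h|_{\delta=1}$ are $\mathcal O(\kappa^{j_*+1})$. Since $\kappa\le\varepsilon^{a/2}$, Proposition 4.2(ii) gives

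$$
\|\mathcal D\Sigma\|+\|\mathcal Dg\|\le C\lambda^{3/2}(\kappa^{j_*}+\varepsilon^{M/2})\le\frac{\varepsilon}{GT}.\tag{5.1}
$$

By (S1), commuting a scalar operator with $\chi_j$ gains a factor $h$. Therefore

$$
\Sigma=J+\mathcal O(\kappa),\qquad g=w(hD)+\mathcal O(\kappa),\qquad g=g^{\rm sc}I+\mathcal O(\nu),\tag{5.2}
$$

where $g^{\rm sc}=\mathcal O(1)$ is scalar.

**Step 3: the unweighted bound.** Since $\mathsf M$ is self-adjoint, $\mathcal L^*J+J\mathcal L=0$. So along $\partial_tv=\mathcal Lv$,

$$
\frac d{dt}\langle J\Sigma v,v\rangle=\langle J(\mathcal D\Sigma)v,v\rangle .
$$

By (5.2), $-\operatorname{Re}\langle J\Sigma v,v\rangle\simeq\|v\|^2$. By (5.1), the propagator of $\mathcal L$ is uniformly bounded on $[0,T_*]$.

**Step 4: exponential conjugation.** Replace $g$ by $g^\flat$, which changes $\mathcal Dg$ by $O(\varepsilon^\infty)$. Let $B=\lambda^{1/10}$ and $A\in\mathfrak B((j+2)B)$. Lemma 3.2 and the last relation in (5.2) give

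$$
\|[Gg^\flat,A]\|\le C\lambda_0^CG\big(h(j+2)B+\nu\big)\|A\|\le\frac{j+6}4\|A\| .
$$

Summing the series for $\exp(\tau\operatorname{ad}(Gg^\flat))$, we obtain

$$
\|e^{\tau Gg^\flat}Ae^{-\tau Gg^\flat}\|\le(4/3)^6\|A\|\qquad\big(A\in\mathfrak B(2B),\ |\tau|\le1\big).
$$

By Proposition 4.2(i), $\mathcal Dg^\flat$ is an element of $\mathfrak B(2B)$ plus an error $O(\lambda^2e^{-K})$. Conjugating this error costs at most $e^{CG}$, and $G\le K^{1/5}$. Hence $y=e^{Gg^\flat}v$ solves

$$
\partial_ty=(\mathcal L+\mathcal E)y+e^{Gg^\flat}F,\qquad\mathcal E=G\int_0^1e^{\tau Gg^\flat}(\mathcal Dg^\flat)e^{-\tau Gg^\flat}d\tau,\qquad\|\mathcal E\|\le\frac{C\varepsilon}T .
$$

Step 3 and Duhamel's formula give $\sup\|y\|\le C\big(\|y(0)\|+\int\|e^{Gg^\flat}F\|\big)$.

**Step 5: comparison of the weights.** The operator $g^\flat-w(hD)$ has norm at most $C\lambda_0^C\kappa$, and its shifts satisfy $|q|\le C\lambda_0$. Conjugation by $W^\tau$ multiplies the norm of each shift by at most $e^{CGh|q|}\le2$. So

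$$
\|W^\tau(g^\flat-w(hD))W^{-\tau}\|\le\kappa^{1/2}\qquad(0\le\tau\le1).
$$

Differentiate $e^{\tau Gg^\flat}W^{-\tau}$ and its inverse in $\tau$, and apply Gronwall's lemma. Both have norm at most $e^{\kappa^{1/2}G}$ at $\tau=1$. With Step 4, this proves the proposition. ∎

## 6. Birkhoff normal form and energy estimate

### 6.1 Birkhoff normal form for the low frequencies

**Lemma 6.1.** *If $a$ is small enough, then $\|\Pi_{\le\lambda_0}u\|_s\le C\varepsilon$ and $\|\Pi_{(\lambda_0,\lambda_1]}u\|\le C\varepsilon^{M+4}$.*

*Proof.* Let $z=\Pi_{\le\lambda_1^2}u$. It lives in a space of dimension $O(\lambda_1^4)$, on which $p$ is a constant parameter. Apply Lemma A.1 to polynomials on this space, with the Poisson bracket and $\mathsf h=\sum_{m\le m_*}\delta^{m-2}H_m$.

The operator $\operatorname{ad}H_2$ is diagonal in complex monomials, with eigenvalues $i\sum\sigma_j\omega_{n_j}$, $n_j\ge2$. Let $\mathsf Z$ be the spectral projection onto its kernel, and let $\mathsf R$ be its inverse on the complement. Both commute with rotations.

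The automorphism $e^{-\operatorname{ad}\chi}$, at $\delta=1$, is composition with a formal map tangent to the identity. Let $\Xi$ and $\Xi'$ be this map and its inverse, truncated at degree $m_*$. They are equivariant, so they send spherical polynomials of degree $L$ to polynomials of degree at most $m_*L$.

By (2.4) and Proposition 2.4(i), all coefficients below are bounded by $C\lambda_1^C$, with an exponent depending only on $m_*$ and $\rho$. We choose $a$ so that these finitely many powers of $\lambda_1$ are at most $\varepsilon^{-1/2}$. With $y=\Xi(z)$, we then have

$$
\|y-z\|_{3/4}\le C\varepsilon^{3/2},\qquad z=\Xi'(y)+O(\varepsilon^{m_*}).
$$

By (3.1) and (4.2), $\Pi_{>\lambda_1^2}u=O(\varepsilon^\infty)$. So $z$ solves the Hamiltonian system of $\sum_{m\le m_*}H_m$ up to an error $O(\lambda_1^C\varepsilon^{m_*})$.

Take $\mu_n$ from Proposition 2.4(ii) with $m=m_*$, and let $I(y)=\sum_{n\ge2}\mu_n\|y_n\|^2$. This function commutes with $H_2$ and with all resonant monomials of degree at most $m_*$. Hence the bracket of $I\circ\Xi$ with $\sum_{m\le m_*}H_m$ has only terms of degree above $m_*$. Uniformly in $X$,

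$$
|I(y(t))-I(y(0))|\le CT\varepsilon^{m_*}=C\varepsilon^{2M+10}.\tag{6.1}
$$

First take $X=\ell^{2/\theta_0}$. By (1.3), $\Pi_{>X/m_*}u(0)=O(\varepsilon^\infty)$, so $I(y(0))=O(\varepsilon^\infty)$. We have $\mu_n\ge1$ for $n>\lambda_0/m_*$. Thus (6.1) gives $\|\Pi_{>\lambda_0/m_*}y\|\le C\varepsilon^{M+4}$. Applying $\Xi'$ proves the second claim.

Next let $n\le\lambda_0$ be large, and take $X=(\log n)^{4/\theta_0}$. Then $\mu_n\ge1$, and $I(y(0))\le C\|\Pi_{>X}y(0)\|_{3/4}^2$. So (6.1) gives

$$
\|u_n\|\le C\varepsilon\,e^{-(\log n)^4/2}+C\varepsilon^{3/2}.
$$

The remaining finitely many modes are bounded by the energy. Summing with the weight $n^{2s}$ proves the first claim. ∎

### 6.2 The intermediate frequencies

Let $n\ge\lambda_1/8$, and let $n_1$ be the largest degree of an argument. By (2.5) and Lemma 3.1,

$$
e^{\Phi(n)}\|\Pi_nX_m(u_{n_1},\dots,u_{n_{m-1}})\|\le C^mn^{3/4}\Big(n_1^{3/4}e^{\bar\Phi(n_1)}\|u_{n_1}\|\Big)\prod_{j\ge2}n_j^4e^{\bar\Phi(n_j)/4}\|u_{n_j}\| .\tag{6.2}
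$$

By (4.2), the factor in parentheses is at most $1$. By the triangle rule, summing over $n_1$ costs at most $3m\prod_{j\ge2}n_j$. So (4.3) makes the sum over all degrees and all $m$ converge.

If two arguments have degree above $K$, then (4.3) leaves a spare factor $e^{-\Phi(K)/4}$. Hence

$$
\text{the terms with two arguments of degree above }K\text{ contribute at most }Cn^{3/4}e^{-\Phi(n)-\Phi(K)/4}.\tag{6.3}
$$

**Lemma 6.2.** *For every integer $\lambda\in[\lambda_1,\Lambda]$, we have $\|u_\lambda\|\le\exp\big(-\Phi(\lambda)-\frac18\Phi(K)\big)$.*

*Proof.* Put $G=\Phi(\lambda)$ and $w(y)=\zeta_3(y)\Phi(\lambda y)/G$. Here $\zeta_3$ is smooth, supported in $[\frac12,2]$, with $0\le\zeta_3\le1$ and $\zeta_3(1)=1$. Then $W\le e^{\Phi(D)}$, with equality in degree $\lambda$.

Let $v=\Pi_{[\lambda/4,4\lambda]}u$. We split the nonlinear terms of its equation into three groups.

- Terms with $m>K$ are $O(e^{-K})$ by (2.4). They remain negligible after multiplication by $W$.
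- Terms with two arguments of degree above $K$ are bounded by (6.3).
- Every other term has exactly one argument of degree above $K$, because $K^2<\lambda/4$. These terms sum to $\sum_{m\le K}A_m(\Pi_{\le K}u)\Pi_{>K}u$.

The last group, together with the linear term, equals $\mathcal Lv$ up to contributions from degrees within $K^2$ of $\lambda/4$ or $4\lambda$. There $W=1$, and these contributions are $O(\lambda^2e^{-\Phi(K)})$ by (4.2). Thus

$$
\partial_tv=\mathcal Lv+F,\qquad\|WF\|\le C\lambda^2e^{-\Phi(K)/4}.
$$

By (1.3) and (3.1), $\|Wv(0)\|\le e^{-\Phi(K)}$. By (3.2), $\kappa^{1/2}G=o(\Phi(K))$. Finally, $T\Lambda^4\le e^{\Phi(K)/200}$ by the choice of $M$. The lemma follows from Proposition 5.1. ∎

### 6.3 Energy estimate and proof of the main theorem

**Lemma 6.3.** *We have $\|\Pi_{>\Lambda}u\|_{3/4}\le\frac14e^{-\Phi(\Lambda)}$ and $\|\Pi_{>\Lambda}u\|_s\le\varepsilon$.*

*Proof.* Put $\bar u=\Pi_{\le\Lambda}u$, $v=u-\bar u$ and $K=\Lambda^{1/100}$. We first show that

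$$
\|\Pi_{>\Lambda}\nabla H(\bar u)\|_{3/4}\le e^{-\Phi(\Lambda)-\Phi(K)/10}.\tag{6.4}
$$

Terms with $m>K$ are $O(e^{-K})$. In the other terms $n\le K\Lambda$, and there are two cases. If two arguments have degree above $K$, we use (6.3). Otherwise $n_1\ge\Lambda/2$, and we insert Lemma 6.2 in (6.2). In both cases the gain exceeds the polynomial losses, which proves (6.4).

Let $\bar A=\int_0^1d^2H(\bar u+\tau v)\,d\tau$ and $\mathcal J'=J\Pi_{(\Lambda,R]}$. Then $\partial_tv=\mathcal J'(\bar Av+\nabla H(\bar u))$. Since $\mathcal J'$ is skew,

$$
\frac d{dt}\langle\bar Av,v\rangle=\langle(\partial_t\bar A)v,v\rangle+2\langle\bar Av,\mathcal J'\nabla H(\bar u)\rangle .
$$

By (2.4) and Lemma 4.1, $\bar A$ is coercive and $\partial_t\bar A$ is bounded, as forms on $H^{3/4}$. Using (1.3) and (6.4), we get

$$
\|v(t)\|_{3/4}\le Ce^{Ct}\,e^{-\Phi(\Lambda)-\Phi(K)/10}.
$$

Since $\Phi(K)\ge T/\varepsilon$ by (3.1), the first claim follows. Interpolating with $\|u\|_{s+3/2}\le Ce^{Ct}$ gives $\|v\|_s\le C\exp(CT-\Phi(\Lambda)/(s+1))\le\varepsilon$. ∎

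**Proof of Theorem 1.1.** We improve both inequalities in (4.2). Lemmas 6.1, 6.2 and 6.3 give

$$
\|e^{\Phi(D)}\Pi_{>\lambda_0}u\|_{3/4}\le C\lambda_1\varepsilon^4+\Lambda^2\varepsilon^{M/8}+\tfrac14\le\tfrac12 .
$$

For the Sobolev norm, Lemma 6.1 handles $n\le\lambda_0$ and Lemma 6.3 handles $n>\Lambda$. By (4.2), the degrees in $(\lambda_0,\lambda_1^2]$ contribute at most $\lambda_1^{2s}\varepsilon^M\le\varepsilon^2$. By (3.1), those in $(\lambda_1^2,\Lambda]$ contribute $O(\varepsilon^\infty)$. Hence $\|u\|_s\le C\varepsilon$.

By continuity, the solution of (4.1) exists on $[0,T]$ and satisfies this bound, uniformly in $R$. By Lemma 4.1 and the Arzelà–Ascoli theorem, a subsequence converges in $C^0([0,T];H^{s-1})$ as $R\to\infty$. By (4.4), the limit solves (2.3). Since $s-1\ge s_*$, Proposition 2.1 gives the required solution of (1.1), with $\psi_1$ and $\dot c$ of size $O(\varepsilon)$.

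The difference $v$ of two small solutions solves $\partial_tv=J\Pi_{\ge2}\bar Av$, where $\bar A$ is the average of $d^2H$ along the segment joining them. The energy $\langle\bar Av,v\rangle$ gives uniqueness. Negative times follow from the symmetry $(t,\psi)\mapsto(-t,-\psi)$. ∎

## Appendix A. Formal normal forms

**Lemma A.1.** *Let $\mathfrak i$ be an ideal of a Lie algebra, and let $\mathsf h_0,e$ be elements of the algebra. Let $\mathsf R,\mathsf Z:\mathfrak i\to\mathfrak i$ be linear maps with $f=[\mathsf h_0,\mathsf Rf]+\mathsf Zf$. Consider a formal series $\mathsf h=\mathsf h_0+\delta e+\sum_{j\ge1}\delta^j\mathsf h_j$ with $\mathsf h_j\in\mathfrak i$. Then there are $f_j\in\mathfrak i$ such that $\chi=\sum\delta^j\mathsf Rf_j$ satisfies*

$$
e^{\operatorname{ad}\chi}\mathsf h=\mathsf h_0+\delta e+\sum_{j\ge1}\delta^j\mathsf Zf_j .
$$

*If $F$ commutes with the right side modulo $\delta^{j+1}$, then $e^{-\operatorname{ad}\chi}F$ commutes with $\mathsf h$ modulo $\delta^{j+1}$.*

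*Proof.* Given $\chi_i=\mathsf Rf_i$ for $i<j$, let $f_j$ be the coefficient of $\delta^j$ in $\exp(\operatorname{ad}\sum_{i<j}\delta^i\chi_i)\mathsf h-\delta e$. Adding $\delta^j\mathsf Rf_j$ to the generator leaves the lower coefficients unchanged. It turns $f_j$ into $f_j+[\mathsf Rf_j,\mathsf h_0]=\mathsf Zf_j$. The last statement holds because $e^{\operatorname{ad}\chi}$ is an automorphism. ∎
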